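\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\def\H{{\bf H}}
\def\R{{\bf R}}
\def\B{\mathcal{B}}
\def\G{\mathcal{G}}
\def\db{\bar\partial}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Grafting along bounded laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that grafting along a fixed bounded measured lamination is a real-analytic diffeomorphism of the Teichm\"uller space of an arbitrary hyperbolic surface. We then prove that every point of this space is reached from the base surface by grafting along exactly one bounded measured lamination. In particular, every quasisymmetric circle homeomorphism is the boundary map of a unique bounded grafting of the hyperbolic plane. This extends the theorems of Scannell--Wolf and Dumas--Wolf to all infinite-dimensional Teichm\"uller spaces.
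\end{abstract}

\maketitle

\section{Introduction}

To graft a hyperbolic surface along a weighted geodesic, one cuts it open along the geodesic and fills the gap with a Euclidean band whose width is the weight. Thurston extended this operation to measured laminations and used it to parametrize complex projective structures (see \cite{KT}, \cite{KP}, or Section 2). Grafting is the imaginary counterpart of an earthquake \cite{Mc}: an earthquake slides the two sides of a leaf along each other, while grafting pulls them apart.

Grafting the hyperbolic plane $\H$ along a bounded measured lamination $\lambda$ produces a conformal disk. Its ideal boundary is identified with that of $\H$ by a quasisymmetric map $h_\lambda$. Now let $M=\H/G$ be any hyperbolic surface. Its Teichm\"uller space $T(M)$ consists of the classes $[\alpha]=PSL_2(\R)\circ\alpha$ of quasisymmetric maps which conjugate $G$ to a Fuchsian group. Let $ML_b(M)$ be the set of $G$-invariant bounded measured laminations. Each $\lambda\in ML_b(M)$ defines the \emph{grafting map}
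$$
\gr_\lambda:T(M)\to T(M),\qquad \gr_\lambda[\alpha]=[h_{\alpha_*\lambda}\circ\alpha].
$$

For a closed surface, Scannell and Wolf \cite{SW} proved that $\gr_\lambda$ is a real-analytic diffeomorphism. This followed work of Tanigawa \cite{Ta} on $2\pi$-integral laminations and of McMullen \cite{Mc} on one-dimensional Teichm\"uller spaces. Dumas and Wolf \cite{DW} proved, for a closed surface, that $\lambda\mapsto[h_\lambda]$ is a homeomorphism onto $T(M)$, in analogy with Thurston's earthquake theorem. Both proofs rest on integration over the surface and on the finite dimension of $T(M)$. The corresponding questions for the hyperbolic disk belong to the third group of problems in Schlenker's survey \cite{Sch}. To our knowledge they have remained open for $\H$ and for surfaces of infinite type. The recent solutions of the related problems of Thurston and Mess in \cite{DS} and \cite{PSS} concern compact convex cores.

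We answer both questions for every hyperbolic surface, with no restriction on its topology or injectivity radius (see Theorem \ref{t:SW}).

\vskip .2cm
\noindent{\bf Theorem 1.} {\it For every hyperbolic surface $M$ and every $\lambda\in ML_b(M)$, the map $\gr_\lambda:T(M)\to T(M)$ is a real-analytic diffeomorphism.}
\vskip .2cm

Infinitesimal earthquakes identify $ML_b(M)$ with the tangent space of $T(M)$ at the base point \cite{Ga}. The resulting topology on $ML_b(M)$ is the uniform weak* topology of Miyachi and \v Sari\'c \cite{MS}. Our second result uses this Banach space structure (see Theorem \ref{t:DW}).

\vskip .2cm
\noindent{\bf Theorem 2.} {\it For every hyperbolic surface $M$, the map $\lambda\mapsto[h_\lambda]$ is a $C^1$ diffeomorphism of $ML_b(M)$ onto $T(M)$.}
\vskip .2cm

It follows that $T(M)$ contracts along grafting rays, and that a simply connected domain is determined by the boundary correspondence between its Riemann map and its dome (see Corollaries \ref{c:rays} and \ref{c:dome}).

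We follow the method which \v Sari\'c \cite{Sa} used for earthquakes. If a uniform statement fails, one moves the place of failure to a base point by M\"obius maps and passes to weak limits, using the Douady--Earle extension to measure Teichm\"uller distance. Here the method shows that the derivative of $\gr_{t\lambda}$ is continuous in $t$ in the operator norm. Its invertibility can therefore be carried from $t=0$ to $t=1$ once we have a uniform lower bound.

This lower bound is the main new step. Like the argument of \cite{SW}, it uses integration by parts over the hyperbolic and flat pieces. A bounded deformation need not be square integrable, so we need a weight which decays as fast as area grows. An explicit tensor on the ideal triangle (Lemma \ref{l:Q}) allows exactly this rate of decay.

Two further ideas are borrowed. The relation between changing the lamination and changing the surface comes from \cite{DW}, which builds on Bonahon \cite{Bo}. Comparing the collapsing map of a grafting with a harmonic map is due to Tanigawa \cite{Ta}; our comparison uses the solution of the Schoen conjecture \cite{Ma}, \cite{BH}.

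\section{Preliminaries: Bounded Grafting}

We pass freely between the half-plane, disk and hyperboloid models of $\H$. Circle homeomorphisms preserve orientation. They are \emph{normalized} if they fix $0,1,\infty$, and \emph{$K$-quasisymmetric} if they have a $K$-quasiconformal extension.

We recall some standard facts (see \cite{GL}). Let $f^\beta$ be the normalized quasiconformal self-map of $\H$ with Beltrami coefficient $\beta$. Let $\B$ be the Banach space of bounded coefficients $y^2\bar\varphi$, with $\varphi$ holomorphic. For normalized $\alpha$, the map $\nu\mapsto[f^\nu\circ\alpha]$ on a fixed small ball in $\B$ is a holomorphic chart of $T(\H)$ centered at $[\alpha]$. It identifies the tangent space with $\B$, and the Teichm\"uller norm is uniformly comparable to the supremum norm.

There is a holomorphic map $\Psi$ from a ball in $L^\infty$ to $\B$ with $[f^\beta]=[f^{\Psi(\beta)}]$. Its derivative $\Pi$ at $0$ is a projection onto $\B$ of the form $\Pi\beta(x)=\iint\beta\varphi_x$. Here $\varphi_x$ is a holomorphic quadratic differential of hyperbolic norm at most $Ce^{-2d(x,\cdot)}$. If $\Pi\beta=0$, then in the disk model the Cauchy transform $U$ of $\beta$ vanishes on the circle. It is a vector field with $\db U=\beta$, and in the hyperbolic metric
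\begin{equation}\label{e:U}
|U(p)|\le C\int_\H\bigl(1+d(p,q)^{-1}\bigr)e^{-2d(p,q)}|\beta(q)|\,dA(q).
\end{equation}
Extending $\beta$ by reflection, the derivative of $f^{t\beta}$ at $t=0$ is
\begin{equation}\label{e:V}
V_\beta(z)=-\frac{z(z-1)}{\pi}\iint_{\bf C}\frac{\beta(\zeta)\,d^2\zeta}{\zeta(\zeta-1)(\zeta-z)}.
\end{equation}
Boundary values of $V_\nu$ identify $\B$ with the Zygmund vector fields on the circle modulo Killing fields. A sequence in $\B$ converges \emph{weakly} if it is bounded and converges locally uniformly. For bounded sequences this is equivalent to uniform convergence of the normalized boundary fields.

\begin{definition}
A measured lamination $\lambda$ of $\H$ is bounded if the supremum $\|\lambda\|$ of the masses of geodesic arcs of length $1$ is finite. It is finite if it has finitely many leaves. A sequence $\lambda_n$ converges weakly if $\sup\|\lambda_n\|<\infty$ and the measures $\lambda_n$ on the space of geodesics converge in the weak* sense.
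\end{definition}

Bounded sequences have weakly convergent subsequences. The leaves meeting a ball of radius $R$ have mass at most $C(R)\|\lambda\|$, and those with a common endpoint have mass at most $\|\lambda\|$. If $\alpha$ is $K$-quasisymmetric, then $\|\alpha_*\lambda\|\le C(K)\|\lambda\|$.

Regard $\H$ as the hyperboloid in $\R^{2,1}$ and choose $o\in\H$ off the atoms of $\lambda$. Let $n_\ell$ be the unit normal of a leaf $\ell$ with $\la o,n_\ell\ra\le0$. Define a convex function on the closed Klein disk by
$$
u_\lambda(y)=\int\max\{\la(1,y),n_\ell\ra,0\}\,d\lambda(\ell).
$$
Affine functions correspond to Killing fields, and $\dot E(\lambda)=u_\lambda|_{S^1}\,\partial_\theta$ is the infinitesimal left earthquake along $\lambda$. By Gardiner \cite{Ga} and Hu \cite{Hu}, $\dot E:ML_b(\H)\to\B$ is a bijection, and $\|\dot E(\lambda)\|$ is comparable to $\|\lambda\|$. We write $\lambda(u)$ for its inverse. Leaves at distance more than $R$ from $o$ contribute $O(\|\lambda\|e^{-R})$ to $u_\lambda$. Hence $\dot E$ preserves weak convergence, and by compactness so does its inverse.

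Let $P\subset S^1$ be a finite set whose gaps have lengths in $[\delta,2\delta]$, and triangulate the polygon that it spans. For a Zygmund field $u$, define $u^P$ on each gap to be the Killing field which agrees with $u$ at the vertices of the adjacent triangle.

\begin{lemma}\label{l:interp}
For every triangulation, $\|u^P\|\le C\|u\|$ and $|u^P-u|\le C\delta\|u\|$.
\end{lemma}

\begin{proof}
Let $u$ be normalized with $\|u\|=1$. The slopes of a Zygmund function over adjacent intervals of lengths $\delta$ and $t\ge\delta$ differ by $O(1+\log(t/\delta))$. Use a stereographic coordinate in which the three vertices are bounded. The interpolating field is a quadratic polynomial, and by divided differences its coefficients are $O(1/\delta)$. Thus $u^P$ differs from the piecewise linear interpolant of $u$ by a function of size $O(\delta)$ and Lipschitz constant $O(1)$. That interpolant is within $O(\delta)$ of $u$, and its slope has jumps $O(1)$. So the second differences of $u^P$ with step $t$ are $O(t)$, both for $t\ge\delta$ and for $t\le\delta$.
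\end{proof}

The lower convex envelope of $u_\lambda|_P$ is bent along a finite lamination $\lambda^P$, and $\dot E(\lambda^P)=\dot E(\lambda)^P$ for a triangulation containing $\lambda^P$. Therefore
\begin{equation}\label{e:approx}
\|\lambda^P\|\le C\|\lambda\|,\qquad \lambda^P\to\lambda\ \text{ weakly as }\delta\to0.
\end{equation}
If $P$ contains both endpoints of a leaf of $\lambda$, then the envelope is affine along that leaf, so no leaf of $\lambda^P$ crosses it.

We use Mess's model of grafting \cite{Me}.

\begin{definition}
The grafted surface $\Sigma=\Sigma_\lambda\subset\R^{2,1}$ is the graph of the Legendre transform of $u_\lambda(y)-\sqrt{1-|y|^2}$. It is an entire convex spacelike $C^1$ graph. Its induced metric is the Thurston metric, and its Gauss map $\kappa:\Sigma\to\H$ is the collapsing map.
\end{definition}

This agrees with Thurston's construction \cite{BB}. For finite $\lambda$, the surface consists of \emph{faces}, on which $\kappa$ is isometric, and of a flat \emph{band} $\R\times[0,t]$ for each leaf of weight $t$. On a band we use the coordinate $s+iy$, so that $\kappa(s+iy)=\ell(s)$ is an arclength parametrization of the leaf.

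We need the following description of the projective structure for finite $\lambda$ (see \cite{KT}, \cite{KP}). A \emph{stratum} is a face or a line $y=\mathrm{const}$ in a band. On each stratum $\sigma$, the inverse of $\kappa$ extends to a conformal embedding $j_\sigma:\H\to\Sigma$. The hyperbolic metric of $j_\sigma(\H)$ is at least the Thurston metric, with equality on $\sigma$. In the band over the leaf $(0,\infty)$ we have $j_{y+y'}(z)=j_y(e^{iy'}z)$ for small $y'$.

\begin{lemma}\label{l:geom}
Let $\|\lambda\|\le B$. Then $\Sigma_\lambda$ is conformally a disk, and its Thurston metric is $e^{2v}$ times its Poincar\'e metric, where $0\le v\le C(B)$. For the Thurston metric, $v$ is $2$-Lipschitz and $\kappa$ is a $1$-Lipschitz $C(B)$-quasi-isometry.

Identify $\Sigma_\lambda$ conformally with $\H$ so that the boundary map of $\kappa$ is normalized, and let $h_\lambda$ be the inverse of this boundary map. If $\lambda_n\to\lambda$ weakly, then $h_{\lambda_n}\to h_\lambda$ uniformly, and $\kappa_n\to\kappa$, $v_n\to v$ locally uniformly.
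\end{lemma}

\begin{proof}
First let $\lambda$ be finite. The preimage under $\kappa$ of a unit ball has diameter and area at most $C(B)$, which gives the claims about $\kappa$. Let $\theta$ be the polar angle about $x\in\H$, and let $D$ be the preimage of the closed unit ball about $x$. On $\Sigma\setminus D$ the form $\kappa^*d\theta$ has period $2\pi$ and norm at most $1/\sinh d(x,\kappa)$. Its $L^2$ norm, and hence the modulus of this annulus, is at most $C(B)$. So $\Sigma$ is a disk and $D$ has Poincar\'e diameter at least $c(B)>0$. Consequently $v\le C(B)$ somewhere within bounded distance of $D$. The Schwarz lemma for the maps $j_\sigma$ gives $v\ge0$, and Bieberbach's inequality for them gives $|\nabla v|\le2$. Thus $v\le C(B)$ everywhere.

Suppose that $\lambda_n\to\lambda$ weakly and that these bounds hold for $\lambda_n$. Then $u_{\lambda_n}\to u_\lambda$. The Legendre transforms converge too, and being convex and $C^1$, they converge in $C^1$ on compact sets. The preimages under $\kappa_n$ of a compact set stay in a compact set. The normalized uniformizing maps are uniformly bi-Lipschitz, so they subconverge to a conformal homeomorphism $\Sigma_\lambda\to\H$. The bounds pass to the limit, the functions $v_n$ are equicontinuous, and the boundary maps of converging uniform quasi-isometries converge. Apply this first to \eqref{e:approx} and then to an arbitrary sequence.
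\end{proof}

\section{The derivative of the grafting map}

Let $\beta$ be a smooth bounded Beltrami coefficient and let $\ell$ be a geodesic. Subtract from $V_\beta$ a Killing field which agrees with it at the endpoints of $\ell$, and write the result along $\ell$ as $\zeta_\ell(s)\ell'(s)$. The complex function $\zeta_\ell$ is defined up to a real constant. For finite $\lambda$, define a Beltrami coefficient on $\Sigma_\lambda$ by
$$
A_\lambda\beta=\beta\ \text{ on the faces},\qquad A_\lambda\beta=\tfrac12\zeta_\ell'(s)\ \text{ on the band over }\ell.
$$
For any bounded $\lambda$, let $\Gamma_\lambda$ be the expression of $\gr_\lambda$ in the charts centered at $[id]$ and $[h_\lambda]$.

\begin{proposition}\label{p:analytic}
The map $\Gamma_\lambda$ extends holomorphically, with a universal bound, to a ball of universal radius in the complexification of the real Banach space $\B$. Put $L_\lambda=d\Gamma_\lambda(0)$. Then $(\lambda,\nu)\mapsto L_\lambda\nu$ preserves weak convergence, and $L_\lambda=\Pi A_\lambda$ for finite $\lambda$.
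\end{proposition}

\begin{proof}
Let $\lambda$ be finite. A point of the complexification is a pair $\nu=(\nu_1,\nu_2)$ of harmonic coefficients on the upper and lower half-planes. Let $f$ be the corresponding normalized map of the sphere. For a leaf $\ell$ from $a$ to $b$, put
$$
c_\ell(s)=\frac{d}{ds}\log\frac{f(\ell(s))-f(a)}{f(\ell(s))-f(b)}.
$$
By M\"obius invariance we may compute it with $a=0$, $b=\infty$, $\ell(s)=i$. Interior regularity shows that it is holomorphic in $\nu$ and that $|c_\ell-1|\le C\|\nu\|$. Let $m(\nu)\in L^\infty(\Sigma_\lambda)$ equal $\nu_1$ on the faces and $(c_\ell-1)/(c_\ell+1)$ on the bands.

We claim that $\Gamma_\lambda(\nu)=\Psi(m(\nu))$ when $\nu$ is symmetric. Let $\Sigma'=\Sigma_{f_*\lambda}$, whose strata correspond to those of $\Sigma$. Define $F:\Sigma\to\Sigma'$ by $F=j'_\sigma\circ f\circ\kappa$ on the stratum $\sigma$. On a band, in local conformal coordinates, $F(s+iy)=\int c_\ell\,ds+iy$. Thus $F$ is a local homeomorphism with Beltrami coefficient $m(\nu)$. The set $f(\kappa(\sigma))$ lies within bounded distance of the corresponding stratum of $f_*\lambda$, and $j'_\sigma$ does not increase distances. So $\kappa'\circ F$ is at bounded distance from $f\circ\kappa$. Hence $F$ is proper, is a homeomorphism, and has boundary map $h_{f_*\lambda}\circ f\circ h_\lambda^{-1}$. This proves the claim. Differentiating gives $L_\lambda=\Pi A_\lambda$.

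For general $\lambda$ and small symmetric $\nu$, Lemma \ref{l:geom} shows that $\Gamma_{\lambda^P}(\nu)\to\Gamma_\lambda(\nu)$ weakly. Vitali's theorem, applied to the values at each point of $\H$, gives the bounded holomorphic extension. By the same lemma, $\Gamma_\lambda(\nu)$ is weakly continuous in $(\lambda,\nu)$. So is $L_\lambda\nu$, because $\|\Gamma_\lambda(t\nu)-tL_\lambda\nu\|\le Ct^2\|\nu\|^2$.
\end{proof}

Define $\G:\B\to T(\H)$ by $\G(u)=[h_{\lambda(u)}]$. Let $\Lambda(u)$ denote $L_{\lambda(u)}$, regarded as a map from $\B$ to the tangent space at $\G(u)$. The next proof is the argument of \cite[Theorem 4.1]{Sa}.

\begin{proposition}\label{p:cont}
The map $\G$ is continuous, and in every chart of $T(\H)$ the map $\Lambda$ is continuous for the operator norm.
\end{proposition}

\begin{proof}
Let $\|u_n-u\|\to0$. We claim that the distance between $\gr_{\lambda(u_n)}[f^\nu]$ and $\gr_{\lambda(u)}[f^\nu]$ tends to $0$, uniformly for $\nu$ in a small ball. Otherwise there are $\nu_n$, representatives $a_n,b_n$ of these two classes, and points $z_n$ at which the Beltrami coefficient of the Douady--Earle extension of $a_nb_n^{-1}$ is bounded away from $0$.

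Choose M\"obius maps $\delta_n,\gamma_n,\delta_n'$ such that $\delta_n(z_n)=i$ and such that $\delta_nb_n\gamma_n$ and $\delta_n'a_n\gamma_n$ are normalized. Along a subsequence, $\gamma_n^*\nu_n$ converges weakly, and $\gamma_n^*u_n$ and $\gamma_n^*u$ have the same weak limit. By Lemma \ref{l:geom} the two normalized maps have the same limit. Thus $\delta_n'a_nb_n^{-1}\delta_n^{-1}\to id$. The extension is conformally natural and depends continuously, with its derivatives, on the boundary map \cite{DE}. This contradicts the choice of $z_n$.

In particular $\G(u_n)\to\G(u)$. The transition from the chart at $\G(u_n)$ to the chart at $\G(u)$ is therefore holomorphic and bounded on a fixed ball. In the latter chart the maps $\nu\mapsto\gr_{\lambda(u_n)}[f^\nu]$ converge uniformly and have uniformly bounded second derivatives. Hence their derivatives at $0$ converge in norm.
\end{proof}

\begin{proposition}\label{p:C1}
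The map $\G$ is $C^1$, and $d\G(u)=-i\Lambda(u)$.
\end{proposition}

\begin{proof}
First let $\lambda$ be finite, with weights $t_\ell>0$, and let $\dot\lambda$ assign real numbers $\dot t_\ell$ to its leaves. Changing the widths of the bands at these rates has infinitesimal Beltrami coefficient $-\dot t_\ell/(2t_\ell)$ on the bands. Shearing $\H$ to the left at these rates before grafting shears the bands, with coefficient $-i\dot t_\ell/(2t_\ell)$. The second deformation represents $L_\lambda\dot E(\dot\lambda)$. So the first represents $-iL_\lambda\dot E(\dot\lambda)$.

Now fix $u,w\in\B$ and put $\lambda_s=\lambda(u+sw)$. A compact interval of parameters splits into finitely many intervals on each of which $\lambda_s^P$ lies in a fixed triangulation and has affine weights. There the derivative of $\dot E(\lambda_s^P)$ is $w^P$. The curve $s\mapsto[h_{\lambda^P_s}]$ therefore has velocity $-iL_{\lambda_s^P}w^P$, which is uniformly bounded by Lemma \ref{l:interp}. Teichm\"uller distance is lower semicontinuous under uniform convergence, so $s\mapsto\G(u+sw)$ is Lipschitz. By Proposition \ref{p:analytic} and dominated convergence, for each $x\in\R$,
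\begin{equation}\label{e:eval}
\frac{d}{ds}h_{\lambda_s}(x)=V_{\mu_s}(h_{\lambda_s}(x)),\qquad \mu_s=-iL_{\lambda_s}w.
\end{equation}

In a chart, each function $[h]\mapsto h(x)$ is weakly continuous and has bounded second derivative. Thus its differential is weakly continuous. These differentials separate tangent vectors. By \eqref{e:eval}, the bounded difference quotients of $\G(u+sw)$ converge weakly to $-i\Lambda(u+sw)w$. This expression is norm continuous in $s$. Integrating at each point of $\H$ shows that it is also the derivative in norm. Proposition \ref{p:cont} completes the proof.
\end{proof}

\section{Infinitesimal rigidity via a weighted flux}

\begin{theorem}\label{t:linear}
If $\|\lambda\|\le B$, then $L_\lambda:\B\to\B$ is invertible and $\|L_\lambda^{-1}\|\le C(B)$.
\end{theorem}

The proof needs two lemmas and an integral inequality. At a point of an ideal triangle, let $e_1,e_2,e_3$ be the unit vectors pointing to the vertices, and let $e_k^\perp$ be $e_k$ rotated by a right angle.

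\begin{lemma}\label{l:Q}
On an ideal triangle there are smooth functions $c_k\ge0$ with sum $1$ such that $Q=\sum c_k\,e_k^\perp\otimes e_k^\perp$ satisfies $|\dv Q|\le1$, and $Q=N\otimes N$ on the sides, where $N$ is the unit normal.
\end{lemma}

\begin{proof}
Let $w_k\in\R^{2,1}$ be future null vectors representing the vertices. Write $x=\sum t_kw_k$, and put $b_k=-\la x,w_k\ra$ and $c_k=t_kb_k$. Then $e_k=w_k/b_k-x$, so $\sum c_k=1$ and $\sum c_ke_k=0$. On the side opposite to a vertex, the corresponding $c_k$ vanishes and the other two vectors are tangent to the side. This gives the boundary condition.

We have $e_k(t_k)=1/b_k-t_k$, $e_k(b_k)=-b_k$ and $\dv e_k=-1$. Hence $\dv(c_ke_k)=1-3c_k$. Since $Q=I-\sum c_k\,e_k\otimes e_k$ and $\nabla_{e_k}e_k=0$,
$$
\dv Q=-\sum(1-3c_k)e_k=-(e_1+e_2+e_3).
$$
The angles $\theta_k$ between the three vectors lie in $[0,\pi]$ and add up to $2\pi$. Therefore $|e_1+e_2+e_3|^2=1-8\prod\cos(\theta_k/2)\le1$.
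\end{proof}

For a smooth coefficient $\beta$ with $|\beta|+|\nabla\beta|$ bounded, put
$$
[\beta]_x=\sup_{x'\in\H}e^{-d(x,x')/2}\bigl(|\beta|+|\nabla\beta|\bigr)(x').
$$
On an ideal triangle, let $Z^\beta$ be $V_\beta$ minus the Killing field which agrees with $V_\beta$ at the vertices.

\begin{lemma}\label{l:local}
At a point $x$ of a geodesic $\ell$ we have $|\mathrm{Im}\,\zeta_\ell|+|\zeta_\ell'|\le C[\beta]_x$. At a point $x$ of an ideal triangle we have $|QZ^\beta|\le C[\beta]_x$.
\end{lemma}

\begin{proof}
We may assume that $x=i$ and $[\beta]_i=1$. Then $|\beta(\zeta)|^2\le(1+|\zeta|^2)/|\mathrm{Im}\,\zeta|$. Formula \eqref{e:V} and interior regularity give
$$
|V_\beta(i)|+|\nabla V_\beta(i)|\le C,\qquad |V_\beta(t)|\le C(|t|^{1/2}+|t|^{3/2})\quad(t\in\R).
$$
Taking $\ell=(0,\infty)$ proves the first claim.

For the second, put the $k$-th vertex at $\infty$. The other vertices are $-a$ and $b$, where $a,b\ge0$ and $ab\le1$. Up to sign,
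$$
\la Z^\beta,e_k^\perp\ra=\mathrm{Re}\,V_\beta(i)-\frac{bV_\beta(-a)+aV_\beta(b)}{a+b}.
$$
By symmetry assume $a\le b$. Then $a\le1$ and $a(b^{-1/2}+b^{1/2})\le2$, so the right side is bounded.
\end{proof}

Now let $\lambda$ be finite. Extend its leaves to a locally finite ideal triangulation of $\H$ by repeatedly bisecting boundary arcs. This divides $\Sigma$ into \emph{pieces}, which are ideal triangles and bands. On a band put $Q=\partial_y\otimes\partial_y$ and $Z^\beta=\zeta_\ell(s)$. Then $\db Z^\beta=A_\lambda\beta$ on each piece. Across each edge, the normal component of $Z^\beta$ is continuous and the tangential component jumps by a constant.

In the rest of this section, norms, derivatives and integrals on $\Sigma$ refer to the Thurston metric, and derivatives are taken piece by piece. For a vector field $Z$ we write $\nabla_XZ=\partial Z\cdot X+\db Z\cdot\bar X$ in a unit complex frame. Let $r$ be the Poincar\'e distance to $i\in\H\cong\Sigma$, and put $\omega=1/\cosh r$. Its Poincar\'e Laplacian is $-2\omega^3$. Since $v\ge0$,
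\begin{equation}\label{e:weight}
|\nabla\omega|\le\omega,\qquad\Delta\omega\le0.
\end{equation}

\begin{proposition}\label{p:flux}
Suppose that $|\beta|+|\nabla\beta|=O(e^{-\epsilon d(i,\cdot)})$ for some $\epsilon>0$. Let $U\in W^{1,2}_{loc}$ be a vector field on $\Sigma$ with $\int\omega(|U|^2+|\nabla U|^2)<\infty$. Then $Z=Z^\beta-U$ satisfies
$$
\int_\Sigma\omega|\partial Z|^2\le\int_\Sigma\omega\bigl(|\db Z|^2+2|\db Z|\,|QZ|\bigr).
$$
\end{proposition}

\begin{proof}
The right side is finite by Lemma \ref{l:local}. By density we may assume that $U$ is smooth with compact support. On the boundary of a piece $\Omega$, let $N$ be the outward normal and $e$ the positively oriented unit tangent. Write $Z=nN+\tau e$, use a prime for the derivative along $e$, and define
$$
\mathcal F(\Omega)=\int_{\partial\Omega}\bigl(\omega n\tau'-\tfrac12n^2\,\partial_N\omega\bigr)\,ds.
$$
The two contributions of each edge cancel, because the constant jump of $\tau$ does not enter. On a fixed piece, $Z$ and $\nabla Z$ grow at most linearly with distance, by \eqref{e:V}, while $\omega$ decays exponentially. So we may integrate by parts.

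Put $S=2Q-I$, which is symmetric and traceless, and
$$
X=(\dv Z)Z-\nabla_ZZ,\qquad \xi=2\,d\omega(Z)Z-|Z|^2\nabla\omega=Z^2\,\overline{\nabla\omega}.
$$
The edges are geodesics, so $\la X,N\ra=n\tau'-\tau n'$ on them. Also $SN=N$. Integrating $(\omega n\tau)'$ along each edge gives
$$
2\mathcal F(\Omega)=\int_{\partial\Omega}\bigl\la\omega X-\tfrac12|Z|^2\nabla\omega-\tfrac12S\xi,\,N\bigr\ra\,ds.
$$
Let $K\in\{-1,0\}$ be the curvature of $\Omega$. Direct differentiation gives
\begin{align*}
\dv X&=2|\partial Z|^2-2|\db Z|^2-K|Z|^2,\\
X-\tfrac12\nabla|Z|^2&=-2\,\db Z\cdot\bar Z,\\
\dv(S\xi)&=\la\dv S,\xi\ra+\la SZ,Z\ra\Delta\omega+4\,\mathrm{Re}\bigl(\db Z\cdot\overline{SZ}\cdot\overline{\nabla\omega}\bigr).
\end{align*}
The divergence theorem now yields
\begin{align*}
\mathcal F(\Omega)=\int_\Omega\Bigl\{&\omega\bigl(|\partial Z|^2-|\db Z|^2\bigr)-2\,\mathrm{Re}\bigl(\db Z\cdot\overline{QZ}\cdot\overline{\nabla\omega}\bigr)\\
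&-\tfrac12K\omega|Z|^2-\tfrac12\la\dv Q,\xi\ra-\tfrac12\la QZ,Z\ra\Delta\omega\Bigr\}.
\end{align*}
On both kinds of pieces $Q\ge0$ and $|\dv Q|\le-K$. Since $|\xi|=|Z|^2|\nabla\omega|$, the second line is nonnegative by \eqref{e:weight}.

Sum over an exhaustion by finite unions of pieces whose outer edges tend to infinity. By Lemma \ref{l:local}, $n$ and $\tau'$ tend to $0$ uniformly on the outer edges. These edges are uniform quasigeodesics of the Poincar\'e metric. So the integral of $\omega$ along each is at most a constant times the visual angle of the arc that it cuts off. The arcs have disjoint interiors, hence the total flux tends to $0$. The inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:linear}]
It suffices to prove that $\|\nu\|\le C(B)\|L_\lambda\nu\|$. Indeed, the operators $L_{t\lambda}$, $0\le t\le1$, are then uniformly bounded below, and in charts they depend continuously on $t$ by Proposition \ref{p:cont}. Since $L_0$ is the identity, all of them are invertible. Constants below depend only on $B$.

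Suppose that $\|\lambda_k\|\le B$, $\|\nu_k\|=1$ and $\|L_{\lambda_k}\nu_k\|\to0$. After applying M\"obius maps, $|\nu_k(i)|\ge1/2$. Choose $\epsilon_k\to0$ with $\|L_{\lambda_k}\nu_k\|/\epsilon_k\to0$, and put $\chi_k=(\cosh d(i,\cdot))^{-\epsilon_k}$. We regard functions on $\H$ as functions on $\Sigma$ by composing with $\kappa$, and we drop the index $k$. By Lemma \ref{l:geom}, $\chi\le Ce^{-c\epsilon r}$, so $\int\omega\chi^2\le C/\epsilon$. By \eqref{e:approx}, Proposition \ref{p:analytic} and dominated convergence, we can replace $\lambda$ by a finite lamination of norm at most $CB$ in such a way that $\mu=L_\lambda\nu$ satisfies
\begin{equation}\label{e:mu}
\int_\Sigma\omega\chi^2|\mu|\to0.
\end{equation}

Since $\Pi(A_\lambda\nu-\mu)=0$, there is a field $U$ on $\Sigma$ with $\db U=A_\lambda\nu-\mu$ and $|U|\le C$. By elliptic regularity, $\nabla U$ has bounded $L^2$ norm on unit balls. Put $Z=Z^{\chi\nu}-\chi U$. We have $[\nu]_x\le C$ and $[(\chi-\chi(x))\nu]_x\le C\epsilon\chi(x)$. Thus Lemma \ref{l:local} gives
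\begin{equation}\label{e:Z}
|\db Z|\le\chi(|\mu|+C\epsilon),\qquad |QZ|\le C\chi\bigl([\nu]+|U|+\epsilon\bigr)\le C\chi.
\end{equation}
Define
$$
\mathcal E=\int_\Sigma\omega\bigl(|\partial Z|^2+|\db Z|^2\bigr),\qquad \mathcal M(F)=\epsilon\int_\Sigma\omega\chi^2|F|,
$$
so that $\mathcal M(1)\le C$. Proposition \ref{p:flux}, \eqref{e:mu} and \eqref{e:Z} imply
\begin{equation}\label{e:E}
\mathcal E\le o(1)+C\mathcal M(QZ/\chi).
\end{equation}
In particular $\mathcal E$ is bounded.

Next we recover $\nu$ from $Z$. Let $D=|\db Z|$ on the faces and $D=|\partial_yZ|=|\partial_y(\chi U)|$ on the bands. Then $D/\chi$ has bounded $L^2$ norm on unit balls. On the faces, $\chi\nu=\db Z+\db(\chi U)$. Pair this with the kernel $\varphi_x$ of $\Pi$ and apply Stokes' theorem to the last term. The boundary terms are the differences of $\chi U$ across the bands, which are integrals of $\partial_y(\chi U)$. Hence $|\Pi(\chi\nu)(x)|\le C\int e^{-2d(x,\kappa)}D$. Also $|\Pi(\chi\nu)(x)-\chi(x)\nu(x)|\le C\epsilon\chi(x)$. Therefore
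\begin{equation}\label{e:nu}
|\nu(x)|\le C\epsilon+C\int_\Sigma e^{-3d(x,\kappa)/2}\,D/\chi.
\end{equation}
The part of this integral over $d(x,\kappa)>R$ is $O(e^{-R/2})$.

Say that a sequence of functions $F$ \emph{controls} a sequence $F'$ if for each $\eta>0$ there are $R$ and $C'$ such that $|F'(p)|\le\eta+C'\int_{B(p,R)}|F|$ for all $p$ and all large $k$. The weight $\omega\chi^2$ varies by a bounded factor on balls of radius $R$. So in this case $\mathcal M(F)\to0$ implies $\mathcal M(F')\to0$.

We have $\mathcal M((D/\chi)^2)\le2\epsilon\mathcal E\to0$, and so $\mathcal M(D/\chi)\to0$. By \eqref{e:nu}, $D/\chi$ controls $|\nu|$. By Cauchy's estimates and $\|\nu\|=1$, $|\nu|$ controls $[\nu]$. By Lemma \ref{l:local} and \eqref{e:U}, $[\nu]+|\mu|$ controls $|U|$. Together with \eqref{e:mu} and \eqref{e:Z}, this gives $\mathcal M(QZ/\chi)\to0$. Then $\mathcal E\to0$ by \eqref{e:E}, and $\nu(i)\to0$ by \eqref{e:nu}. This is a contradiction.
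\end{proof}

\section{Bounds on the grafting measure}

Theorem \ref{t:linear} is useful only while $\|\lambda\|$ stays bounded. We prove one bound for each of the two main theorems.

\begin{proposition}\label{p:b1}
If $\lambda$ is bounded and $\|(h_\lambda)_*\lambda\|\le b$, then $\|\lambda\|\le C(b)$.
\end{proposition}

\begin{proof}
Let $m=\|\lambda\|>0$. Take a unit arc of mass at least $m/2$, and let $\ell_1,\ell_2$ be the first and last leaves that meet it. If they share an endpoint, then $m/2\le b$. Otherwise they bound a region $\Omega$ whose ideal boundary consists of two closed arcs $I$ and $J$. Let $\ell_0$ be the complete geodesic perpendicular to both, and let $\phi(x)$ be the signed distance to $\ell_0$ from the point of $\Omega$ nearest to $x$. For $R\ge1$, let $\psi$ be $(\phi+R)/(2R)$ truncated to $[0,1]$. We choose the sign so that $\psi=0$ near $I$ and $\psi=1$ near $J$.

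Take $\lambda^P$ with $P$ containing the endpoints of $\ell_1$ and $\ell_2$, and consider $\psi\circ\kappa$ on $\Sigma_{\lambda^P}$. We modify it beyond each outermost leaf with both endpoints in $I$. Let $\sigma$ be the face adjacent to that leaf on the side toward $\ell_0$. The map $j_\sigma$ embeds the half-plane beyond the leaf into the part of the surface beyond $\sigma$. Use $\psi\circ j_\sigma^{-1}$ on the image and $0$ on the rest of that part. The result is Lipschitz, because $\psi$ has compact support in the closed half-plane. Do the same for $J$, with the value $1$. These changes take place in a compact set. By conformal invariance, leaves with both endpoints in $I$, or both in $J$, now contribute nothing to the Dirichlet energy.

The region $\Omega$ contributes at most $e^R$. The leaves from $I$ to $J$ have mass at most $Cm$. Along each of them $\psi$ is monotone, so $\int|\psi'|^2\le1/(2R)$. At distance $t$ outside $\Omega$ we have $|\nabla\psi|\le1/(2R\cosh t)$, and there the support of $\nabla\psi$ is covered by $CRe^t$ unit balls. The outside, with its bands, thus contributes at most $C(1+m)/R$.

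The total energy bounds the modulus of the curves joining $h_{\lambda^P}(I)$ to $h_{\lambda^P}(J)$. This modulus is at least $1/\pi$ times the distance between the geodesics corresponding to $\ell_1$ and $\ell_2$. Letting the mesh of $P$ tend to $0$, the distance $d$ between the corresponding leaves of $(h_\lambda)_*\lambda$ satisfies
$$
d\le\pi e^R+C(1+m)/R.
$$
On the other hand, $m/2\le b(d+1)$. Choosing $R$ large in terms of $b$ bounds $m$.
\end{proof}

\begin{proposition}\label{p:b2}
If $\lambda$ is bounded and $h_\lambda$ is $K$-quasisymmetric, then $\|\lambda\|\le C(K)$.
\end{proposition}

\begin{proof}
We first bound $v$. In this part we use the Poincar\'e metric on $\Sigma\cong\H$, and constants depend only on $K$. By \cite{Ma} and \cite{BH}, $h_\lambda^{-1}$ extends to a harmonic quasi-isometry $g$ whose constants depend only on $K$. The interior gradient estimate gives $|dg|\le C$. The function $d(\kappa,g)$ is bounded, although we have no uniform bound yet. Put
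$$
w=\cosh d(\kappa,g),\qquad \Phi=\log w-v/3,\qquad F=e^{\Phi/8}.
$$
We claim that there are $c,C>0$ such that, for each $\omega$ which is the square of a smooth compactly supported function,
\begin{equation}\label{e:F}
\int F\Bigl(8\Delta\omega+\frac27\frac{|\nabla\omega|^2}{\omega}\Bigr)\ge\int\omega\Bigl(\Bigl(\frac3{10}+ce^{2v}\Bigr)F-C\Bigr).
\end{equation}
Our proof uses only that $g$ is harmonic and $|dg|\le C$. By Lemma \ref{l:geom} we may therefore keep $g$ and assume that $\lambda$ is finite.

Regard $\kappa$ and $g$ as maps to $\R^{2,1}$, so that $w=-\la\kappa,g\ra$ and $\Delta g=|dg|^2g$. Let $\Theta=d\kappa$ on the faces and $\Theta=d\kappa+n_\ell\,dy$ on the bands, with $n_\ell$ pointing toward increasing $y$. Then $\dv\Theta=|d\kappa|^2\kappa$, with no singular part on the edges. Write
$$
-\frac{\la\Theta,g\ra+\la\kappa,dg\ra}{w}=d\log w+\Xi,
$$
so that $\Xi$ vanishes on the faces. Let $X,\hat X,Y$ be the values of $d\kappa,\Theta,dg$ on a unit vector. Use the subscripts $1$ and $2$ for components parallel and perpendicular to the geodesic from $g$ to $\kappa$. Summing over an orthonormal frame, we have $\sum X_1\hat X_1=\sum X_1^2$, and differentiation gives
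\begin{align*}
\dv(d\log w+\Xi)&=\sum\Bigl(X_2^2+Y_2^2-\frac{(X_2+\hat X_2)Y_2}{w}+\frac{(X_1-Y_1)(\hat X_1-Y_1)}{w^2}\Bigr)\\
&\ge q-Ce^v/w,\qquad\text{where } q=\sum(X_2^2+X_1^2/w^2).
\end{align*}
On a face, $q\ge e^{2v}$. On a band, let $\theta$ be the angle between the leaf and this geodesic, and let $T=\tanh d(\kappa,g)$. Then
$$
q=e^{2v}(1-T^2\cos^2\theta)\ge e^{2v}T^2\sin^2\theta=|\Xi|^2.
$$
The Thurston metric is $C^{1,1}$, and $\Delta v$ equals $e^{2v}-1$ on the faces and $-1$ on the bands. Hence
$$
\dv(d\Phi+\Xi)\ge\tfrac13+q_0-Ce^v/w,
$$
where $q_0=\frac23e^{2v}$ on the faces and $q_0=q$ on the bands. Multiply by $\omega F$, integrate by parts, and use
$$
|\Xi||\nabla\omega|\le\tfrac78\omega|\Xi|^2+\tfrac27|\nabla\omega|^2/\omega,\qquad 2|\Xi||\nabla\Phi|\le|\Xi|^2+|\nabla\Phi|^2.
$$
It follows that the left side of \eqref{e:F} is at least
$$
\int\omega F\Bigl(\frac13+\frac{q_0+|\nabla\Phi|^2}{16}-\frac{Ce^v}{w}\Bigr).
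$$

Since $|\nabla v|\le2e^v$, differentiating along a leaf gives $|\nabla\Phi|\ge e^v(T|\cos\theta|-2/3)-C$ on the bands. Whether or not $T|\cos\theta|\ge5/6$, we conclude that $q_0+|\nabla\Phi|^2$ is at least a fixed multiple of $e^{2v}$ where $v$ is large. There this term absorbs $Ce^v/w$. Where $v$ is bounded and $w$ is large, the difference $1/3-3/10$ absorbs both $Ce^v/w$ and $ce^{2v}$, if $c$ is small. Where both are bounded, so is $F$. This proves \eqref{e:F}.

For the original $\lambda$, the functions $F$ and $v$ are bounded. So by cutting off we can apply \eqref{e:F} to $\omega=(\cosh r)^{-a}$, where $r$ is the distance to any point $p$ and $a=1.001$. Here $|\nabla\omega|\le a\omega$, $\Delta\omega\le a(a-1)\omega$ and $8a(a-1)+2a^2/7<3/10$. As $F\ge e^{-v/24}$, we obtain $\int\omega e^v\le C$. Since $\Delta v\ge-1$, the mean value inequality gives $e^{v(p)}\le A$, with $A=A(K)$.

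It remains to bound $\|\lambda\|$ in terms of $A$. Choose $R$ such that a hyperbolic ball of radius $R/(2A)$ has area greater than $4R^2+1$. Next choose $\eta>0$ with the following property. If two disjoint geodesics cross an arc of length $2\eta$, then the part of the region between them within distance $R$ of the arc has area at most $1$, and every geodesic between them which meets this part crosses the arc.

If $\|\lambda\|$ is large in terms of $R$ and $\eta$, some arc of length $\eta$ has mass greater than $2R+1$. For fine $P$, an arc of length $2\eta$ then has $\lambda^P$-mass greater than $2R$. Take $p\in\Sigma_{\lambda^P}$ over this arc, with band width greater than $R$ on each side. The Thurston ball $B(p,R)$ meets the faces in area at most $1$ and the bands in area at most $4R^2$. But for fine $P$ we have $e^v\le2A$ on this ball, by Lemma \ref{l:geom}. So it contains a Poincar\'e ball of radius $R/(2A)$. Since $v\ge0$, this contradicts the choice of $R$.
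\end{proof}

\section{The grafting maps and the contractibility}

We use Hadamard's criterion. Let $f$ be a $C^1$ local diffeomorphism between connected complete Banach--Finsler manifolds, with $\|df^{-1}\|$ bounded on the preimage of every bounded set. Then paths lift and $f$ is a covering. If the target is $T(\H)$, which is simply connected \cite{DE}, then $f$ is a diffeomorphism.

\begin{theorem}\label{t:SW}
For every Fuchsian group $G$ and every $\lambda\in ML_b(\H/G)$, the map $\gr_\lambda$ is a real-analytic diffeomorphism of $T(\H/G)$.
\end{theorem}

\begin{proof}
In the charts of $T(\H)$ centered at $[\alpha]$ and $\gr_\lambda[\alpha]$, the map $\gr_\lambda$ is $\Gamma_{\alpha_*\lambda}$. It is therefore real-analytic, with derivative $L_{\alpha_*\lambda}$. If $\gr_\lambda[\alpha]$ lies in a bounded set, then $\|(h_{\alpha_*\lambda}\circ\alpha)_*\lambda\|$ is bounded. By Proposition \ref{p:b1}, so is $\|\alpha_*\lambda\|$. Theorem \ref{t:linear} and Hadamard's criterion show that $\gr_\lambda$ is a real-analytic diffeomorphism of $T(\H)$. It commutes with precomposition by $G$, so it restricts to a diffeomorphism of the fixed submanifold $T(\H/G)$.
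\end{proof}

\begin{theorem}\label{t:DW}
For every Fuchsian group $G$, the map $\lambda\mapsto[h_\lambda]$ is a $C^1$ diffeomorphism of $ML_b(\H/G)$ onto $T(\H/G)$.
\end{theorem}

\begin{proof}
By Proposition \ref{p:C1}, the map $\G:\B\to T(\H)$ is $C^1$ with derivative $-iL_{\lambda(u)}$. By Proposition \ref{p:b2} and Theorem \ref{t:linear}, the inverse of this derivative is bounded on preimages of bounded sets. So $\G$ is a diffeomorphism. It is M\"obius equivariant, and hence it identifies the fixed sets of $G$.
\end{proof}

The first corollary is the grafting version of Theorems 1 and 2 of \cite{Sa}. A lamination on $M$ is \emph{asymptotically trivial} if the mass of a unit arc tends to zero as the arc leaves compact subsets of $M$. A class in $T(M)$ is \emph{asymptotically conformal} if it has a representative whose Beltrami coefficient tends to zero outside compact subsets of $M$.

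\begin{corollary}\label{c:rays}
The map $(t,[h_\lambda])\mapsto[h_{(1-t)\lambda}]$ is a well-defined continuous contraction of $T(M)$. The class $[h_\lambda]$ is asymptotically conformal if and only if $\lambda$ is asymptotically trivial.
\end{corollary}

\begin{proof}
The first statement is immediate from Theorem \ref{t:DW}. For the second, consider all weak limits $\lambda_\infty$ of $\gamma_n^*\lambda$, where the $\gamma_n$ are M\"obius maps and the projections of $\gamma_n(i)$ leave every compact subset of $M$. The lamination $\lambda$ is asymptotically trivial exactly when every $\lambda_\infty$ vanishes. By \cite{EMS}, a class is asymptotically conformal exactly when its Douady--Earle extension is. By Lemma \ref{l:geom}, this holds for $[h_\lambda]$ exactly when every $h_{\lambda_\infty}$ is the identity. The two conditions are equivalent by Theorem \ref{t:DW}.
\end{proof}

Let $\Omega\subsetneq{\bf C}$ be a simply connected domain. Its \emph{dome} is the boundary of the hyperbolic convex hull of its complement in the sphere. The dome is a copy of $\H$ bent along a measured lamination $\lambda$ \cite{EM}, and $\lambda$ is bounded \cite{Br}. Moreover, $\Omega$ is projectively isomorphic to $\Sigma_\lambda$, and $\kappa$ is the nearest point retraction \cite{KT}, \cite{KP}. Thus $h_\lambda$ is the boundary correspondence between the dome and the Riemann map, and Theorem \ref{t:DW} gives the following.

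\begin{corollary}\label{c:dome}
Two simply connected proper subdomains of ${\bf C}$ are M\"obius equivalent if and only if their boundary correspondences between dome and Riemann map agree up to pre- and post-composition with elements of $PSL_2(\R)$.
\end{corollary}

\end{document}
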